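\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\bq}{\mathbf q}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\gsp}{\nabla_{\mathrm{sp}}}
\newcommand{\Crt}{\mathrm{Crt}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[A Parisi formula for the number of critical points]{A Parisi formula for the number of critical points of the spherical mixed $p$-spin glass}
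\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the quenched complexity of the spherical mixed $p$-spin models with finitely many components and no external field. The typical number of critical points with a given energy and a given radial derivative is described by an explicit variational formula over replica symmetry breaking schemes. Where the formula is positive it is the exponential growth rate of this number, and where it is negative there are no critical points. The result covers saddles of every index density, needs no assumption on the Parisi measure, and confirms the prediction of Kent-Dobias and Kurchan.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $2\le p_1<\dots<p_n$ be integers with $p_n\ge3$, and let $\lambda_1,\dots,\lambda_n>0$. The spherical mixed $p$-spin model with mixture $\xi(t)=\sum_j\lambda_jt^{p_j}$ is the random polynomial
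\[
H_N(\sigma)=\sum_{j=1}^n\frac{\sqrt{\lambda_j}}{N^{(p_j-1)/2}}\sum_{1\le i_1,\dots,i_{p_j}\le N}g_{i_1,\dots,i_{p_j}}\sigma_{i_1}\cdots\sigma_{i_{p_j}},
\]
with independent standard Gaussian coefficients, restricted to the sphere of radius $\sqrt N$. We work on the unit sphere $\mathbb S^{N-1}$ with
\[
f(x)=N^{-1}H_N(\sqrt Nx),\qquad \E f(x)f(y)=N^{-1}\xi(x\cdot y).
\]
Write $\mu(x)=x\cdot\nabla f(x)$ for the radial derivative, $\gsp f(x)=\nabla f(x)-\mu(x)x$ for the spherical gradient, and $U(x)=(f(x),\mu(x))$. For $B\subset\R^2$ set
\[
\Crt_N(B)=\#\{x\in\mathbb S^{N-1}:\ \gsp f(x)=0,\ U(x)\in B\}.
\]
The spherical Hessian is $\nabla^2f(x)|_{x^\perp}-\mu(x)$. Uniformly in $x$, its spectrum is close to the semicircle law $\mathrm{sc}$ of variance $\xi''(1)$ shifted by $-\mu(x)$. So $\mu(x)$ determines the fraction of unstable directions at $x$.

The top of this landscape is well understood. The maximum of $f$ converges to the zero temperature Parisi formula \cite{ChenSen,JT}, and Zhou \cite{Zhou} studied which patterns of replica symmetry breaking its minimizer can display for a mixture with $n$ components. A main reason to study these patterns is that they should govern the rest of the landscape. The basic question there, which goes back to Bray and Moore \cite{BM} for Ising spins, is how many critical points of each kind a typical sample has. The limit in probability of $N^{-1}\log\Crt_N(B)$ is called the quenched complexity.

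The annealed complexity $\lim N^{-1}\log\E\Crt_N(B)$ was computed by Auffinger, Ben Arous and \v Cern\'y \cite{ABC} and by Auffinger and Ben Arous \cite{AB}. For pure models, second moment arguments show that it is the typical value in various ranges \cite{Subag17,SZ,AG}. For mixed models, moments are known to match on the exponential scale near the ground state of models close to pure \cite{BSZ}, for large radial derivatives \cite{BS}, and, after truncation, at the ground state of 1-RSB models \cite{HS}. See \cite{Subag26} for a survey. In general the annealed answer is wrong, since it can be positive above the maximum of $f$ \cite{AB}. Using the replicated Kac--Rice method of \cite{RBBC}, Kent-Dobias and Kurchan \cite{KDK} proposed a general solution with replica symmetry breaking, and Kent-Dobias \cite{KD} argued that it is needed even for saddles of extensive index. Related work on the Ising TAP complexity is in \cite{Boursier}. To our knowledge, no published result identifies a positive quenched complexity of these models where it differs from the annealed one.

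In this paper we compute the quenched complexity for every $\xi$ as above. We first define the functional.

\begin{definition}
A \emph{scheme} $\bq$ consists of an integer $k\ge1$ and numbers
\[
0=m_0<m_1<\dots<m_k=1,\qquad 0=q_0<q_1<\dots<q_k=1 .
\]
Put $w_1=1/m_1$ and $w_l=1/m_l-1/m_{l-1}$ for $2\le l\le k$. For a sequence $A=(A_0,\dots,A_k)$ with $A_0=0$, put
\[
\delta_lA=A_l-A_{l-1},\qquad \hat A_l=\sum_{j=l}^km_j\,\delta_jA,\qquad [A]=\hat A_1 .
\]
Products and functions of sequences are taken termwise.
\end{definition}

\begin{definition}
For $\theta=(a,b)\in\R^2$ let
\[
\chi(t)=\sum_j\lambda_j(a+bp_j)t^{p_j},\qquad \zeta(t)=\sum_j\lambda_j(a+bp_j)^2t^{p_j}.
\]
For $\eps\ge0$ and a scheme $\bq$, let $F_l=\xi'(q_l)+\eps\mathbf 1_{l=k}$ and $\rho_l=\hat F_l/\hat q_l$, and define
\begin{equation}\label{eq:P}
\cP_\eps(\theta,\bq)=\frac12\max_{r}\Big\{\sum_{l=1}^kw_l\big(\rho_l\hat r_l^2-\log\rho_l\big)+\big[\zeta(q)+2r\chi'(q)+r^2\xi''(q)\big]\Big\},
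\end{equation}
where $r$ runs over real sequences with $r_0=r_k=0$. With $\cD(\mu)=\int\log|\mu-s|\,\mathrm{sc}(ds)$, set
\begin{equation}\label{eq:Sigma}
\Sigma(E,\mu)=\frac12+\cD(\mu)+\inf_{\theta,\bq}\big\{\cP_0(\theta,\bq)-aE-b\mu\big\}\in[-\infty,\infty).
\end{equation}
\end{definition}

The function maximized in \eqref{eq:P} is a strictly concave quadratic polynomial in $r$. Our main result is the following.

\begin{theorem}\label{thm:main}
The function $\Sigma$ is concave and upper semicontinuous. Let $B\subset\R^2$ be open and convex.
\begin{enumerate}
\item If $\sup_B\Sigma>0$, then $N^{-1}\log\Crt_N(B)\to\sup_B\Sigma$ in probability.
\item If $\sup_{\bar B}\Sigma<0$, then $\Crt_N(B)=0$ with probability tending to one.
\end{enumerate}
\end{theorem}

\begin{remark}
Formula \eqref{eq:Sigma} is the functional of \cite[(27)]{KDK} on hierarchical matrices, after their matrix $D$ is eliminated by \cite[(37)]{KDK}; their $C$ and $R$ are our $q$ and $r+bq$. The replica computation only asks for an extremum. Theorem \ref{thm:main} says which one: a maximum over $r$ inside an infimum over $\bq$.
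\end{remark}

The proof goes through a Parisi formula for a smoothed count. With $dx$ the uniform probability measure on the sphere, let
\[
Z_{N,\eps}(\theta)=\eps^{-(N-1)/2}\int\exp N\Big(\theta\cdot U(x)-\frac{|\gsp f(x)|^2}{2\eps}\Big)dx .
\]

\begin{theorem}\label{thm:smooth}
For all $\eps>0$ and $\theta\in\R^2$, in probability,
\[
\lim_{N\to\infty}N^{-1}\log Z_{N,\eps}(\theta)=\Phi_\eps(\theta):=\inf_\bq\cP_\eps(\theta,\bq).
\]
The function $\Phi_\eps$ is convex and differentiable.
\end{theorem}

Keeping only $k=1$ in \eqref{eq:Sigma} gives the annealed complexity $\Sigma_{\rm ann}$. Schemes with $k=2$ give a computational test for its failure.

\begin{corollary}\label{cor:test}
Suppose $\theta$ minimizes $\zeta(1)/2-aE-b\mu$. For $0<c<1$ let $y=\xi'(c)/\xi'(1)$ and
\[
\Psi(c)=c-y+\log\frac{1-c}{1-y}+\zeta(c)-\frac{\chi'(c)^2}{\xi''(c)+\frac{\xi'(1)-\xi'(c)}{1-c}} .
\]
If $\Psi(c)>0$ for some $c$, then $\Sigma(E,\mu)<\Sigma_{\rm ann}(E,\mu)$.
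\end{corollary}

\begin{example}
Take $\xi(t)=t^2+t^{10}$ and $\mu=0$, so that we count saddles of index about $N/2$. Here $\Sigma_{\rm ann}(E,0)=\frac12\log\frac{23}3-\frac{13}{16}E^2$ is positive for $|E|\le1.1$. We have $a+2b=5E/4$ and $\Psi(c)=\big(\frac57(a+2b)^2-\frac{35}{72}\big)c^2+O(c^3)$. So for $0.67\le E\le1.1$ the mean number of these saddles is exponentially large, and exponentially larger than their typical number.
\end{example}

\begin{remark}
We do not treat external fields. We also do not separate local maxima from saddles of index $o(N)$ with the same $(E,\mu)$. Where $\Sigma=0$ the proof shows only that the count is $e^{o(N)}$.
\end{remark}

We now describe the method. The smoothed count is a spin glass with a two-dimensional spin, made of $x$ and the gradient at $x$, and its covariance is not convex. For the upper bound we adapt Mourrat's contact point argument \cite{Mourrat1,Mourrat2}, which rests on Panchenko's synchronization theorem \cite{PanPotts,PanVector}. That argument needs a comparison function whose gradient is an increasing path of positive semidefinite matrices. The key new step is Lemma \ref{lem:cone}: the replica functional has this property once it is minimized under the constraint that $\rho_l$ is nondecreasing. For the original model the constraint holds automatically, because $\xi'$ is convex. The lower bound is a cavity computation in the spirit of \cite{ASS,Chen13}. Finally, we turn approximate critical points into exact ones by revealing a small part of the disorder in rounds and keeping the points that it pushes in the right direction.

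Section \ref{sec:prelim} collects preliminaries. Sections \ref{sec:upper} and \ref{sec:lower} bound the smoothed count from above and below. Section \ref{sec:exact} relates it to exact critical points, and Section \ref{sec:proofs} proves the results above.

\section{Preliminaries}\label{sec:prelim}

Constants $c,C>0$ do not depend on $N$, and ``w.h.p.'' means with probability tending to one.

\subsection{Hierarchical algebra}
Fix $(m_l)$ and let $\pi_l=m_{l+1}-m_l$. Identify a sequence $A$ with the function equal to $A_l$ on $[m_l,m_{l+1})$ and to $A_k$ at $1$, and write $\|A\|^2=\int_0^1A^2$. We have $\sum_{l\le j}w_l=1/m_j$, and $w_l<0$ for $l\ge2$. Summation by parts gives
\begin{equation}\label{eq:parseval}
[A]=A_k-\sum_{l<k}\pi_lA_l,\qquad \sum_lw_l\hat A_l=A_k,\qquad \sum_lw_l\hat A_l\hat B_l=[AB].
\end{equation}
In particular, for any nondecreasing numbers $\rho_1,\dots,\rho_k$,
\begin{equation}\label{eq:lorentz}
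\sum_lw_l\rho_l\hat r_l^2\le\rho_1[r^2]=\rho_1\big(r_k^2-\|r\|^2\big).
\end{equation}
Define $A*B$ by $\widehat{A*B}=\hat A\hat B$. This is the product of Parisi matrices \cite{MP}. Comparing increments shows that $(A*B)(1)=[AB]$ and, for $u<1$,
\begin{equation}\label{eq:star}
(A*B)(u)=[A]B(u)+[B]A(u)-\int_0^u(A(u)-A(s))(B(u)-B(s))\,ds .
\end{equation}
We use the same formulas for general functions, with $[A]=A(1)-\int_0^1A$. An increasing sequence $A$ has a $*$-inverse $A^{-1}$, and
\begin{equation}\label{eq:inverse}
(A^{-1})_l=-\sum_{j\le l}\frac{\delta_jA}{\hat A_j\hat A_{j+1}}\le0\quad(l<k),\qquad \max_{l\le k}|(A^{-1})_l|\le\frac{A_k}{(\delta_kA)^2}.
\end{equation}
The function $\cL(A)=\sum_lw_l\log\hat A_l$ has differential $[A^{-1}dA]$.

\begin{lemma}\label{lem:P}
Let $0\le\eps\le1$ and let $\bq$ be a scheme.
\begin{enumerate}
\item $\xi'(1)\le\rho_1<\dots<\rho_k$. The quadratic part in $r$ of the braces in \eqref{eq:P} is at most $-\xi'(1)\|r\|^2$.
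\item $\cP_\eps(\theta,\bq)-\cP_\eps(0,\bq)$ is a quadratic form in $\theta$, lying between $0$ and $C|\theta|^2$ with $C=C(\xi)$. Also $\partial_b^2\cP_0\le2\xi''(1)$.
\item $\cP_\eps(0,\bq)\ge-\frac12\log(\xi'(1)+\eps)$.
\item If $q_{k-1}\le1-\delta$, then $|\cP_\eps-\cP_0|\le C_\delta\,\eps(1+|\theta|^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The slopes $\delta_jF/\delta_jq$ are strictly increasing, and $\rho_l$ is their average over $j\ge l$ with weights $m_j\delta_jq$. Their average with weights $\delta_jq$ is $F_k$, and $m_j$ increases. With \eqref{eq:lorentz} this gives (1). The first claim in (2) follows from (1) and $[\zeta(q)]\ge0$. The maximizer satisfies $\|r\|\le C|\theta|$.

For $\eps=0$ and $\theta=(0,1)$, the substitution $R=r+q$ gives
\[
\partial_b^2\cP_0=\max_{R_k=1}\Big\{\sum_lw_l\rho_l\hat R_l^2+[R^2\xi''(q)]\Big\}\le\rho_1+\xi''(1)\le2\xi''(1).
\]
Next, $2\cP_\eps(0,\bq)=\cL(q)-\cL(F)$. By \eqref{eq:inverse}, $\cL$ is nondecreasing in each $A_l$ with $l<k$. Since $F/F_k\le q$, we get (3). Finally, the $\eps$-derivative of the braces is $[r\,(r*q^{-1})]-(F^{-1})_k$, so (4) follows from \eqref{eq:star} and \eqref{eq:inverse}.
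\end{proof}

\subsection{Regularity}
Let $\Omega_N$ be the following event. The derivatives of $f$ of order at most three have operator norm at most $C$ on the ball of radius $2$, and for every $x\in\mathbb S^{N-1}$ the spectral distribution of $\nabla^2f(x)|_{x^\perp}$ is within Kolmogorov distance $N^{-1/20}$ of $\mathrm{sc}$. For $C$ and $N$ large, $\mathbb P(\Omega_N)\ge1-e^{-N}$. Indeed, the first property is the usual bound on the injective norm of a Gaussian tensor. For fixed $x$ the matrix is a GOE, so the second property fails with probability at most $e^{-N^{3/2}}$, even with half the tolerance \cite{AGZ}. As in \cite{Subag21}, a union bound over a net, here of mesh $1/N$, finishes the argument.

\subsection{Perturbations}\label{sec:pert}
Let $\varphi(s)=N^{-1}\log\int e^{Nsg}d\nu$ for a random measure $\nu$ and a random function $g$, and let $\la\cdot\ra$ be the Gibbs average at $s$. Suppose $\mathrm{Var}\,\varphi\le C/N$ near $s$. Write $\Delta^2_\lambda$ for the second difference with step $\lambda$. From $N\lambda\la|g-c|\ra\le\log\la e^{N\lambda(g-c)}+e^{-N\lambda(g-c)}\ra$ with $c=\E\la g\ra$, and from convexity,
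\begin{equation}\label{eq:conc}
\E\la|g-\E\la g\ra|\ra\le\lambda^{-1}\big(\Delta_\lambda^2\E\varphi(s)+CN^{-1/2}\big).
\end{equation}
Take $\lambda=N^{-1/4}$ and $s_N=N^{-1/10+o(1)}$. For a convex $C$-Lipschitz function, the average of $\Delta^2_\lambda$ over $[s_N,2s_N]$ is $O(\lambda^2/s_N)$. So for most $s$ in this interval, the right side of \eqref{eq:conc} is $o(s_N)$.

Suppose this holds and $g$ is an independent centered Gaussian field, whose covariance between replicas $i,j$ is $\mathsf c^{ij}/N$, with $\mathsf c^{11}$ bounded and asymptotically deterministic. Integration by parts in $g$ then gives the Ghirlanda--Guerra identities \cite[Section 3.2]{PanBook}
\begin{equation}\label{eq:GG}
\ell\,\E\la\phi\,\mathsf c^{1,\ell+1}\ra=\E\la\phi\ra\E\la\mathsf c^{12}\ra+\sum_{i=2}^\ell\E\la\phi\,\mathsf c^{1i}\ra+o(1).
\end{equation}
Here $\phi$ is any bounded function of $\ell$ replicas and of the disorder other than $g$. We apply this to fields $g_j$, $j\le j_N$, simultaneously, where $j_N\to\infty$ slowly enough.

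\section{An upper bound for the smoothed count}\label{sec:upper}

\begin{theorem}\label{thm:upper}
For every $\eps>0$, $\theta$ and $\bq$, we have $\limsup_NN^{-1}\E\log Z_{N,\eps}(\theta)\le\cP_\eps(\theta,\bq)$.
\end{theorem}

For $k=1$ this is Jensen's inequality. So fix $\eps$, $\theta$, $k\ge2$ and $(m_l)$. Constants in this section may depend on them.

\subsection{The enriched model}
For a $2\times2$ matrix $Q$ define
\[
\Xi(Q)=\zeta(Q_{11})+(Q_{12}+Q_{21})\chi'(Q_{11})+Q_{22}\,\xi'(Q_{11})+Q_{12}Q_{21}\,\xi''(Q_{11}).
\]
Then $\Xi(Q)=\sum_j\lambda_jT_j\cdot Q^{\otimes p_j}T_j$, where $T_j=(a+bp_j)e_1^{\otimes p_j}+\frac d{ds}(e_1+se_2)^{\otimes p_j}|_{s=0}$. Hence, on positive semidefinite matrices, $\Xi$ and $\nabla\Xi$ are nonnegative and nondecreasing for the order $\preceq$. Also $\nabla\Xi(0)=0$.

Call symmetric matrices $(Q_l)_{1\le l<k}$ \emph{ordered} if $0\preceq Q_1\preceq\dots\preceq Q_{k-1}$. Sums weighted by $\pi_l$ below run over $1\le l<k$. If $Q$ and $Q'$ are ordered, then
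\begin{equation}\label{eq:mono}
\sum_{j\ge l}\pi_jQ_j\preceq\sum_{j\ge l}\pi_jQ'_j\ \text{ for all }l\quad\Longrightarrow\quad\sum_l\pi_l\Xi(Q_l)\le\sum_l\pi_l\Xi(Q'_l).
\end{equation}
To see this, differentiate along the segment from $Q$ to $Q'$, on which $\nabla\Xi$ is ordered, and sum by parts.

Let $(\mathsf w_\alpha)$ be the weights of a Ruelle probability cascade with parameters $m_1,\dots,m_{k-1}$. For the standard facts on cascades used below, see \cite[Chapter 2]{PanBook} and \cite[Sections 14.2--14.3]{Tal}. Let $0\le t\le1$, let $h=(h_l)$ be ordered, and put $h_0=0$, $h_k=h_{k-1}$. Assume
\[
\tau:=\eps+(1-t)\xi'(1)-h^{22}_{k}\ge\eps/4 .
\]
Let $z_1^\alpha,z_2^\alpha\in\R^N$ be centered Gaussian, with independent pairs of coordinates of covariance $h_{\alpha\wedge\alpha'}/N$. With $P_x$ the projection on $x^\perp$, put $V=\sqrt t\,\gsp f(x)+P_xz_2^\alpha$ and
\[
Z_\alpha=\tau^{-(N-1)/2}\int\exp N\Big(\sqrt t\,\theta\cdot U(x)+z_1^\alpha\cdot x-\frac{|V|^2}{2\tau}\Big)dx,\qquad Z=\sum_\alpha\mathsf w_\alpha Z_\alpha .
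\]
Let $\cF_N(t,h)=N^{-1}\E\log Z$, so that $\cF_N(1,0)=N^{-1}\E\log Z_{N,\eps}(\theta)$. Given $f$, the mean of $\log Z$ is $\log\|Z_\alpha\|_{\mathbf m}$, where $\|\cdot\|_{\mathbf m}$ is the iterated $L^{m_l}$ quasi-norm over the increments of $z^\alpha$, and its variance is bounded.

Let $Z'$ be $Z$ with the term $|V|^2/2\tau$ halved. Jensen's inequality gives $\E\log Z'\le CN(1+h_k^{11})$ and $\E\log Z\ge-CN$. Since $Z'/Z=\la e^{N|V|^2/4\tau}\ra$,
\begin{equation}\label{eq:Vbound}
\E\la|V|^2\ra\le C(1+h_k^{11}).
\end{equation}
For bounded $h$, the Gaussian Poincar\'e inequality now shows that $\log Z$ and $\log Z'$ have variance $O(N)$. It follows that $\E\la|V|^4\ra$ is bounded, and that $\E\la\mathbf 1_{|V|>L_0}\ra\to0$ for a large constant $L_0$.

Put $v=-V/\tau$, and for two replicas let
\[
Q^{12}=\begin{pmatrix}x^1\cdot x^2&x^1\cdot v^2\\ v^1\cdot x^2&v^1\cdot v^2\end{pmatrix},\qquad \bar Q_l=\pi_l^{-1}\E\la Q^{12}\mathbf 1_{\alpha^1\wedge\alpha^2=l}\ra .
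\]
The event $\alpha^1\wedge\alpha^2=l$ has probability $\pi_l$. The $\bar Q_l$ are the second moment matrices of a martingale indexed by the levels of the cascade, so they are ordered. Gaussian integration by parts gives, with the increments $\delta_lh$ as variables,
\begin{equation}\label{eq:dF}
2\partial_t\cF_N=\zeta(1)-\E\la\Xi(Q^{12})\ra,\qquad 2\partial_{\delta_lh}\cF_N=e_1e_1^T-\sum_{j\ge l}\pi_j\bar Q_j .
\end{equation}
There is no one-replica term in $v$. This is because $v\perp x$, and because the variation of $\tau$ cancels the variation of the variance of $V$, by the heat equation.

\subsection{The comparison function}
Assume $\delta_lh\succ0$ for $l<k$. For $0=q_0\le\dots\le q_{k-1}<q_k=1$, we now let
\[
F_l=t\xi'(q_l)+h_l^{22}\quad(l<k),\qquad F_k=\xi'(1)+\eps,\qquad\rho_l=\hat F_l/\hat q_l .
\]
Call $q$ \emph{admissible} if $\rho_1\le\dots\le\rho_k$. Since $\hat F_l=m_l\delta_lF+\hat F_{l+1}$, and likewise for $q$, an admissible $q$ satisfies, for $l<k$,
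\begin{equation}\label{eq:adm}
0<\delta_lF\le\rho_l\,\delta_lq,\qquad \rho_{l+1}>t\xi''(q_l).
\end{equation}
The last inequality uses the convexity of $\xi'$ and $\tau>0$. In particular $q$ is strictly increasing. Define
\[
\cS(t,h,q)=\frac12\max_{r_0=r_k=0}\Big\{\sum_lw_l(\rho_l\hat r_l^2-\log\rho_l)+t\big[\zeta(q)+2r\chi'(q)+r^2\xi''(q)\big]+\big[h^{11}q+2h^{12}r\big]\Big\}.
\]
By \eqref{eq:lorentz} the maximum is nondegenerate at admissible points, so $\cS$ is smooth near them.

\begin{lemma}\label{lem:initial}
For admissible $q$ we have $\cF_N(0,h)\le\cS(0,h,q)+o(1)$, uniformly in $q$ and in bounded $h$.
\end{lemma}

\begin{proof}
Since $|P_xz_2|=\min_\mu|z_2-\mu x|$, we have $Z_\alpha\le C\sum_{\mu\in N^{-1}\mathbb Z}Z_\alpha^\mu$, where
\[
Z_\alpha^\mu=\tau^{-N/2}\int\exp N\big(z_1^\alpha\cdot x-|z_2^\alpha-\mu x|^2/2\tau\big)dx .
\]
Fix $\mu$. Let $M_l=\mu-\hat h_l^{12}$ and
\[
K_l=\begin{pmatrix}\beta-\hat h_l^{11}&M_l\\M_l&-\hat F_l\end{pmatrix},\qquad B_l=\max_{y\in\R}\,(1,y)K_l(1,y)^T=\beta-\hat h_l^{11}+\frac{M_l^2}{\hat F_l},
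\]
where $\beta$ is chosen so that $B_1=1/\hat q_1$. We have $K_l=K_{l+1}-m_l\delta_lh$. Hence $B_l\ge B_1>0$, and every matrix on the segment from $K_{l+1}$ to $K_l$ is invertible.

The density of one coordinate of $x$ is at most $C\sqrt N(1-s^2)^{(N-3)/2}$, and $\log(1-s^2)\le B(1-s^2)-1-\log B$ for $B>0$. So for $y\in\R^N$,
\[
\int e^{Ny\cdot x}dx\le C\sqrt NB^{3/2}\exp\frac N2\Big(\frac{|y|^2}B+B-1-\log B\Big).
\]
With $B=B_k$ and $y=z_1+\mu z_2/\tau$, this reads
\[
Z^\mu_\alpha\le C\sqrt NB_k^{3/2}|\det K_k|^{-N/2}\exp\frac N2\big(\beta-1+z^\alpha\cdot K_k^{-1}z^\alpha\big).
\]
Integrating level $l$ of the cascade replaces $K_{l+1}$ by $K_l$ in the exponent, and produces the factor $(\det K_{l+1}/\det K_l)^{N/2m_l}$. As $|\det K_l|=\hat F_lB_l$, we obtain
\[
\|Z_\alpha^\mu\|_{\mathbf m}\le C\sqrt NB_k^{3/2}\exp\frac N2\Big(\beta-1-\sum_lw_l\log(\hat F_lB_l)\Big).
\]
Now $\sum_lw_l(B_l\hat q_l-1-\log(B_l\hat q_l))\le0$, because the first term vanishes and the other weights are negative. By \eqref{eq:parseval}, the last parenthesis is therefore at most
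\[
-\sum_lw_l\log\rho_l+[h^{11}q]-\sum_lw_lM_l^2/\rho_l .
\]
This is a concave quadratic function of $\mu$, since $\sum_lw_l/\rho_l\ge1/\rho_1\ge m_1/F_k$. At its maximum, the sequence defined by $\hat r_l=M_l/\rho_l$ has $r_k=0$, and the last term equals $\sum_lw_l\rho_l\hat r_l^2+2[h^{12}r]$. So the maximum is at most $2\cS(0,h,q)$. Since $\|\cdot\|_{\mathbf m}^{m_1}$ is subadditive and $B_k\le C(1+\mu^2)$, the sum over $\mu$ costs a polynomial factor.
\end{proof}

The next lemma shows that, at a constrained minimizer, the derivatives of $\cS$ have the same form as \eqref{eq:dF}.

\begin{lemma}\label{lem:cone}
Let $q$ be admissible. Let $\omega\in\{0,1\}$ and $\Lambda_1,\dots,\Lambda_{k-1}\ge0$ be not all zero, with $\Lambda_l(\rho_{l+1}-\rho_l)=0$. Suppose that
\[
\mathcal G=2\omega\cS+\sum_{l<k}\Lambda_l\log(\rho_l/\rho_{l+1})
\]
is stationary in $q_1,\dots,q_{k-1}$. Then $\omega=1$, and there is an ordered $Q$ with
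\begin{equation}\label{eq:dG}
\partial_t\mathcal G=\zeta(1)-\sum_l\pi_l\Xi(Q_l),\qquad\partial_{\delta_lh}\mathcal G=e_1e_1^T-\sum_{j\ge l}\pi_jQ_j .
\end{equation}
\end{lemma}

\begin{proof}
If $\omega=1$, let $r$ be the maximizer in $\cS$. If $\omega=0$, replace $r,\zeta,\chi,h^{11},h^{12}$ by zero in what follows. Put $\Lambda_0=\Lambda_k=0$ and
\[
\gamma_l=\omega+\frac{\Lambda_{l-1}-\Lambda_l}{w_l},\qquad\kappa_l=\frac{\hat r_l}{\hat q_l},\qquad\sa_l=\frac1{\hat q_l},\qquad\sbb_l=\frac1{\hat F_l}.
\]
The terms of $\mathcal G$ that contain $\rho$ are $\sum_lw_l(\rho_l\hat r_l^2-\gamma_l\log\rho_l)$. By \eqref{eq:parseval}, their differential is $[D\,dF-X\,dq-2Y\,dr]$, where the sequences $D,X,Y$ are defined by
\[
\hat D=\kappa^2\hat q-\gamma\sbb,\qquad\hat X=\kappa^2\hat F-\gamma\sa,\qquad\hat Y=-\kappa\hat F .
\]
Set
\[
Q_l=\begin{pmatrix}q_l&r_l\\r_l&D_l\end{pmatrix},\qquad W_l=\begin{pmatrix}X_l&Y_l\\Y_l&F_l\end{pmatrix}.
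\]
For $\omega=1$ this gives \eqref{eq:dG}. In both cases, stationarity in $q$ and $r$, together with the definition of $F$, says that
\begin{equation}\label{eq:stat}
W_l=h_l+t\nabla\Xi(Q_l),\qquad0\le l<k .
\end{equation}

We show by induction on $l<k$ that $\delta_lQ\succeq0$. Let
\[
S=\delta_lD-\frac{(\delta_lr)^2}{\delta_lq},\qquad S'=\delta_lX-\frac{(\delta_lY)^2}{\delta_lF}.
\]
We need $S\ge0$. The matrix $\tilde Q=Q_l-Se_2e_2^T$ satisfies $\tilde Q\succeq Q_{l-1}\succeq0$, and $\nabla\Xi(Q_l)=\nabla\Xi(\tilde Q)+\xi''(q_l)Se_1e_1^T$. So \eqref{eq:stat} gives $\delta_lW\succeq t\xi''(q_l)Se_1e_1^T$, that is,
\begin{equation}\label{eq:S1}
S'\ge t\xi''(q_l)S .
\end{equation}
Write $\Delta y=y_{l+1}-y_l$. From $m_l\delta_lA=\hat A_l-\hat A_{l+1}$ we compute
\[
m_lS=\Delta(\gamma\sbb)-\frac{(\Delta\kappa)^2}{\Delta\sa},\qquad m_lS'=\Delta(\gamma\sa)-\frac{(\Delta\kappa)^2}{\Delta\sbb},
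\]
and therefore
\[
m_l(S\,\Delta\sa-S'\Delta\sbb)=\sbb_l\sbb_{l+1}\,\Delta\gamma\,\Delta\rho .
\]
The right side is nonnegative. Indeed, if $\Delta\rho>0$ then $\Lambda_l=0$, and the signs of the weights give $\gamma_l\le\omega\le\gamma_{l+1}$. Thus $S'\le S\,\Delta\sa/\Delta\sbb$. By \eqref{eq:adm},
\[
\frac{\Delta\sa}{\Delta\sbb}=\rho_l\rho_{l+1}\frac{\delta_lq}{\delta_lF}\ge\rho_{l+1}>t\xi''(q_l).
\]
Together with \eqref{eq:S1}, this forces $S\ge0$.

It remains to exclude $\omega=0$. In that case $\kappa=0$, so $\gamma_l\sbb_l$ is nondecreasing, and $\gamma_k\le0$. As $\sbb_l$ is increasing, $\gamma_1\le\gamma_l\le0$ for all $l$. Then $0=\sum_lw_l\gamma_l\le\gamma_1\sum_lw_l=\gamma_1$. Hence $\gamma=0$ and $\Lambda=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Fix $0<\eta_0<\eps/4k$. Let $\mathcal Y$ be the convex set of $(t,h)$ with
\[
0\le t\le1,\qquad\delta_lh\succeq\eta_0I\quad(l<k),\qquad h_k^{22}\le k\eta_0+(1-t)(\xi'(1)+\eps/2).
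\]
On $\mathcal Y$ we have $\tau\ge\eps/4$. For $L$ large and then $\eta$ small, we maximize
\[
G=\cF_N(t,h)-\cS(t,h,q)-\tfrac12\eta e^{Lt}(1+h_k^{11})
\]
over $(t,h)\in\mathcal Y$ and admissible $q$. Bounding $z_1\cdot x$ by the sum of the norms of the increments of $z_1$ gives $\cF_N\le\frac12\hat h_1^{11}+C(1+h_k^{11})^{1/2}$. Taking $r=0$ gives $\cS\ge\frac12\hat h_1^{11}-c\log(1-q_{k-1})-C$. So the maximum is attained, in a compact set that does not depend on $N$.

\emph{Step 1: synchronization.} Let $\tilde v$ be a smooth bounded function of $v$, parallel to $v$ and equal to it for $|V|\le L_0$. Enumerate as $\mathsf c_j$ the polynomials $\prod_{i\le m}(y_i^TQ^{\circ p}y_i)^{n_i}$, where $y_i\in\mathbb Q^2$ and $\circ$ denotes the entrywise power. Let $g_j$ be independent Gaussian polynomials in $(x,\tilde v)$ whose covariance is $\mathsf c_j/N$, evaluated at the overlap matrix of $(x,\tilde v)$. Let $g_0=|\tilde v|^2$. Add $N\sum_{j\le j_N}s^{(j)}g_j$ to the exponent in $Z_\alpha$, with $s^{(j)}\in[s_N,2s_N]$.

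The sum $\sum_js^{(j)}g_j$ and its first two derivatives in $V$ are uniformly $o(1)$ in operator norm, with all moments. So $\cF_N$ and the identities \eqref{eq:dF} change by $o(1)$, and the other properties above persist. The function $\max G$ is convex and Lipschitz in each $s^{(j)}$, and its second differences dominate those of $\cF_N$ at any maximizer. By Section \ref{sec:pert}, we can choose the $s^{(j)}$ so that, at a maximizer, $|\tilde v|^2$ concentrates and \eqref{eq:GG} holds for every $\mathsf c_j$.

Under these conditions, Panchenko's synchronization theorem \cite{PanPotts,PanVector} states that any subsequential limit $\mathsf Q$ of $Q^{12}$ is almost surely positive semidefinite, and is a nondecreasing function of its trace. So two independent samples $\mathsf Q,\mathsf Q'$ from its law, or from its conditional law given $\alpha^1\wedge\alpha^2$, are comparable. Hence $(\mathsf Q^{\otimes p}-\mathsf Q'^{\otimes p})\otimes(\mathsf Q-\mathsf Q')\succeq0$, and by induction $\E\mathsf Q^{\otimes p}\succeq(\E\mathsf Q)^{\otimes p}$ under each conditional law. Therefore
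\begin{equation}\label{eq:jensen}
\E\la\Xi(Q^{12})\ra\ge\sum_l\pi_l\Xi(\bar Q_l)-o(1).
\end{equation}

\emph{Step 2: the maximizer has $t=0$ for large $N$.} Suppose $t>0$, and put $\eta'=\eta e^{Lt}$. Apply the Fritz John conditions to the constraints $\rho_l\le\rho_{l+1}$. By Lemma \ref{lem:cone}, the objective has a nonzero multiplier and \eqref{eq:dG} holds. The set $\mathcal Y$ has a strictly feasible point. So there is $\nu\ge0$, the multiplier of the bound on $h_k^{22}$, such that
\begin{gather}
\sum_{j\ge l}\pi_j(Q_j-\bar Q_j)\preceq\eta'e_1e_1^T+\nu e_2e_2^T+o(1)I\qquad(1\le l<k),\label{eq:K1}\\
\sum_l\pi_l\Xi(Q_l)-\E\la\Xi(Q^{12})\ra\ge L\eta'(1+h_k^{11})+\nu(\xi'(1)+\eps/2)-o(1).\label{eq:K2}
\end{gather}
Let $Q'$ be $\bar Q$ with $\pi_{k-1}^{-1}\mathrm{diag}(2\eta',\nu+\eta')$ added to its last term. It is ordered. By \eqref{eq:K1} and \eqref{eq:mono}, and then by \eqref{eq:Vbound},
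\[
\sum_l\pi_l\Xi(Q_l)\le\sum_l\pi_l\Xi(Q'_l)\le\sum_l\pi_l\Xi(\bar Q_l)+\nu\,\xi'(1+C\eta')+C\eta'(1+h_k^{11}).
\]
Here $C$ does not depend on $L$ or $\eta$, provided $\eta e^L\le1$. Take $L>C$, and $\eta$ so small that $\xi'(1+C\eta e^L)\le\xi'(1)+\eps/2$. Then the last display contradicts \eqref{eq:jensen} and \eqref{eq:K2}.

\emph{Step 3.} By Step 2 and Lemma \ref{lem:initial}, $\max G\le o(1)$. Evaluate $G$ at $t=1$, $h_l=l\eta_0I$ for $l<k$, and the given scheme, which is admissible for small $\eta_0$ by Lemma \ref{lem:P}(1). By \eqref{eq:dF} and \eqref{eq:Vbound}, $|\cF_N(1,h)-\cF_N(1,0)|\le C\eta_0+o(1)$. Let $N\to\infty$, then $\eta\to0$, then $\eta_0\to0$.
\end{proof}

\section{A lower bound for the smoothed count}\label{sec:lower}

In this section $\la\cdot\ra$ is the Gibbs average of $Z_{N,\eps}(\theta)$, and $v=-\gsp f(x)/\eps$.

\begin{theorem}\label{thm:lower}
Suppose that $\la\mathbf 1\{x^1\cdot x^2>1-\delta\}\ra\le e^{-cN}$ w.h.p., for some $\delta,c>0$. Then
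\[
\liminf_NN^{-1}\E\log Z_{N,\eps}(\theta)\ge\inf\{\cP_\eps(\theta,\bq):\ q_{k-1}\le1-\delta\}.
\]
\end{theorem}

\begin{proof}
\emph{Step 1: adding one dimension.} Fix a large $N_1$ and let $N_1/\log N_1\le N\le N_1$. Replace $\theta\cdot U$ by
\[
\mathsf k=(1+s^{(0)})\,\theta\cdot U+\sum_{1\le j\le j_{N_1}}s^{(j)}g_j,\qquad s^{(j)}\in[N_1^{-1/10},2N_1^{-1/10}],
\]
where the $g_j$ are independent fields with covariance $(x\cdot y)^j/N$. This changes all weights by $e^{o(N)}$. Call the partition function $Z_N$, and put $\psi_\eps(z)=\eps^{-1/2}e^{-z^2/2\eps}$.

The covariances of $\sqrt Nf$ and $\sqrt N\mathsf k$ do not depend on the dimension. On an equator of $\mathbb S^N$, the normal derivative $z(x)$ of $\sqrt{N+1}f$ has covariance $\xi'(x\cdot y)$ and is independent of the restricted fields. So the average $Z^{\rm eq}$ of the weight over an equator has the law of
\[
Z_N\la e^{c_N\mathsf k}\psi_\eps(z)\ra_N,\qquad c_N=\sqrt N(\sqrt{N+1}-\sqrt N)\to\tfrac12 .
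\]
Take the equator $g^\perp$, where $g$ is a standard Gaussian vector. Under $\la\cdot\ra_{N+1}$, the density of $g\cdot x$ at zero is $(1+o(1))\sqrt{N/2\pi}\,|g|^{-1}Z^{\rm eq}/Z_{N+1}$. Fix $\sigma\in(0,1)$, write $g=\sqrt{1-\sigma}g'+\sqrt\sigma g''$, and apply Jensen's inequality in $g''$. This gives
\[
\E\log Z_{N+1}-\E\log Z_N\ge\E\log\la e^{c_N\mathsf k}\psi_\eps(z)\ra_N-\E\log\la\psi_\sigma(\sqrt{1-\sigma}\,g\cdot x)\ra_{N+1}-o(1).
\]
The two terms on the right are bounded. Sum over $N$, shift the index in the last term, and average over the $s^{(j)}$. By Section \ref{sec:pert}, we find $N$ and $s^{(j)}$ for which $\mathsf k$ concentrates, \eqref{eq:GG} holds for all powers of $C_{ij}=x^i\cdot x^j$, and
\begin{equation}\label{eq:cavity}
\frac{\E\log Z_{N_1,\eps}(\theta)}{N_1}\ge\frac12\E\la\theta\cdot U\ra_N+\E\log\la\psi_\eps(z)\ra_N-\E\log\la\psi_\sigma(\sqrt{1-\sigma}\,g\cdot x)\ra_N-o(1).
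\end{equation}

\emph{Step 2: the equation for $r$.} Pass to a subsequence that realizes the lower limit and along which the arrays $C_{ij}$ and $R_{ij}=v^i\cdot x^j$ converge in law. By ultrametricity \cite{PanUltra} and \cite[Chapter 2]{PanBook}, the limit of $(C_{ij})$ is the overlap array of a possibly continuous Ruelle cascade. Let $\mathsf q:[0,1)\to[0,1-\delta]$ be the quantile function of $C_{12}$. Put $\mathsf r(u)=\E[R_{12}\,|\,C_{12}=\mathsf q(u)]$, which is in $L^2$ by \eqref{eq:Vbound}. Set $\mathsf q(1)=1$, $\mathsf r(1)=0$, and $\mathsf F=\xi'(\mathsf q)+\eps\mathbf 1_{\{1\}}$. Integration by parts gives
\begin{equation}\label{eq:energy}
\E\la\theta\cdot U\ra\to[\zeta(\mathsf q)+\mathsf r\chi'(\mathsf q)].
\end{equation}
For $y=x^2-C_{12}x^1$ we have $y\cdot\nabla f(x^1)=-\eps R_{12}$. So for continuous $\phi$, integration by parts also gives
\begin{gather*}
-\eps\,\E\la\phi(C_{12})R_{12}\ra=\E\la\phi(C_{12})(\Gamma_1+\Gamma_2-2\Gamma_3)\ra+o(1),\\
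\Gamma_i=(y\cdot x^i)\big(\chi'(C_{1i})+R_{i1}\xi''(C_{1i})\big)+(y\cdot v^i)\,\xi'(C_{1i}).
\end{gather*}
In the limit, each $R_{ij}$ here may be replaced by its conditional mean given $C_{ij}$. Indeed, by \eqref{eq:GG}, the overlap of a third replica with either $i$ or $j$ is conditionally independent of $R_{ij}$ given $C_{ij}$. By ultrametricity, these two marginals determine the joint law of the two overlaps.

In a Ruelle cascade, $C_{ij}=\mathsf q(u_{ij})$ with $u_{12}$ uniform. Given $u_{12}=u$, the law of $(u_{13},u_{23})$ is half of
\[
\int_0^u\delta_{(s,s)}\,ds+u\,\delta_{(u,u)}+\int_u^1(\delta_{(u,s)}+\delta_{(s,u)})\,ds .
\]
Comparing with \eqref{eq:star}, the identity above becomes
\begin{equation}\label{eq:req}
T=T(1)\,\mathsf q,\qquad\text{where}\quad T=\big(\chi'(\mathsf q)+\mathsf r\xi''(\mathsf q)\big)*\mathsf q+\mathsf F*\mathsf r .
\end{equation}

\emph{Step 3: discretization.} Approximate $(\mathsf q,\mathsf r)$ in $L^2$ by schemes with $q_{k-1}\le1-\delta$ and sequences with $r_0=r_k=0$. The $L^2$ gradient in $r$ of the braces in \eqref{eq:P} is the restriction to $[0,1)$ of
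\[
-2\big(\chi'(q)+r\xi''(q)+F*r*q^{-1}\big).
\]
By \eqref{eq:req} and the uniform bound \eqref{eq:inverse} on $q^{-1}$, this gradient tends to zero. By Lemma \ref{lem:P}(1), $r$ is then an approximate maximizer, and
\[
2\cP_\eps(\theta,\bq)=\cL(q)-\cL(F)+[\zeta(\mathsf q)+\mathsf r\chi'(\mathsf q)]+o(1).
\]
The two logarithmic averages in \eqref{eq:cavity} are continuous functionals of the law of the overlap array \cite[Section 1.3]{PanBook}. For a finite cascade, the Gaussian recursion of Lemma \ref{lem:initial} evaluates them as $-\frac12\cL(F)$ and $-\frac12\cL((1-\sigma)q+\sigma\mathbf 1_{\{1\}})$. By \eqref{eq:inverse}, the latter is $-\frac12\cL(q)+O(\sigma/\delta^2)$. With \eqref{eq:energy}, the limit of the right side of \eqref{eq:cavity} is thus $\cP_\eps(\theta,\bq)+O(\sigma/\delta^2)+o(1)$. Let $\sigma\to0$.
\end{proof}

\section{From the smoothed count to critical points}\label{sec:exact}

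We first show that a small ball contributes to the smoothed count about as much as one critical point.

\begin{lemma}\label{lem:cap}
Let $\delta$ be small, $\eps\le\eps_0(\delta)$ and $|\mu'|\le C$. Put
\[
\mathcal X=\{x:\ |\gsp f(x)|\le\eps^{0.49},\ |\mu(x)-\mu'|\le\eps\}.
\]
On $\Omega_N$, for large $N$, every ball $\mathcal B$ of radius $\delta$ satisfies
\[
\eps^{-(N-1)/2}\int_{\mathcal B\cap\mathcal X}e^{-N|\gsp f|^2/2\eps}dx\le\exp N\big(-\tfrac12-\cD(\mu')+C\sqrt\delta\big).
\]
\end{lemma}

\begin{proof}
Let $x,x'\in\mathcal X$ with $|x-x'|\le s\le2\delta$. Put $y=P_xx'$ and $A=\nabla^2f(x)|_{x^\perp}-\mu'$. Then $|x'-x-y|\le s^2$ and
\begin{equation}\label{eq:taylor}
P_x\gsp f(x')=\gsp f(x)+Ay+O(s^2+\eps).
\end{equation}
Suppose $s\ge\eps^{0.3}$. Then $|Ay|\le s^{3/2}/20$. So $y$ is within $s/20$ of the spectral subspace $\{|A|\le\sqrt s\}$, which has dimension at most $C\sqrt sN$. Hence the points $x'$ are covered by $e^{C\sqrt sN}$ balls of radius $s/2$ centered in $\mathcal X$. Iterating, we cover $\mathcal B\cap\mathcal X$ by $e^{C\sqrt\delta N}$ such balls of radius $\eps^{0.3}$.

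On each of them, \eqref{eq:taylor} gives $|\gsp f(x')|^2\ge|\gsp f(x)+Ay|^2+\eps|y|^2-C\eps^{1.09}$. The area of the sphere is $(2\pi e/N)^{N/2}e^{o(N)}$. So a Gaussian integral in $y$ bounds the contribution of the ball by
\[
e^{N(-1/2+C\eps^{0.09}+o(1))}\det(A^2+\eps)^{-1/2}.
\]
On $\Omega_N$, the last factor is at most $e^{-N\cD(\mu')+o(N)}$.
\end{proof}

Call a subset of the sphere \emph{$\delta$-separated} if $|x\pm y|\ge\delta$ for any two distinct points $x,y$ in it.

\begin{theorem}\label{thm:exact}
For all $\delta,\eta>0$ there is $\eps_1>0$ with the following property. Let $S>\eta$ and $U'\in\R^2$. Suppose that w.h.p.\ there is a $\delta$-separated set of $e^{NS}$ points with $|\gsp f|\le\eps_1$ and $|U-U'|\le\eps_1$. Then w.h.p.\ $f$ has at least $e^{N(S-\eta)}$ critical points with $|U-U'|\le\eta$.
\end{theorem}

The proof uses a selection lemma. Let $G$ be a centered Gaussian field with covariance $\vartheta(x\cdot y)$, where $\vartheta$ is $\xi$ or $\xi'$. Let $J_x$ be the linear span of the Gaussian variables $G(x)$ and $w\cdot\nabla G(x)$, $w\perp x$.

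\begin{lemma}\label{lem:select}
Let $\mathcal A$ be a deterministic $\delta$-separated set, $d\ge\log^2N$ and $1\le m\le N$. For $x\in\mathcal A$, let $Y_x$ be a standard Gaussian vector of dimension at most $d$ with coordinates in $J_x$, and let $y_x$ be a deterministic vector with $|y_x|\le\sqrt d$. For large $N$, with probability at least $1-e^{-cd}$, at least $\lfloor e^{-Cmd}|\mathcal A|\rfloor$ points satisfy
\[
|Y_x-y_x|\le2^{-m}\sqrt d .
\]
Here $c$ and $C$ depend only on $\xi$ and $\delta$.
\end{lemma}

\begin{proof}
Let $P\ge2$ be the degree of $\vartheta$. The covariance of a nonzero element of $J_x$ with $G(\cdot)$ has as its top-degree part a nonzero polynomial of degree $P$, divisible by the linear form $x$. So the spaces $J_x$ of $P+1$ separated points contain no common unit vector. A choice of one unit vector from each involves at most $2P+2$ vectors of $\R^N$. By compactness, these unit vectors cannot all lie in a ball of radius $c$, uniformly in $N$.

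Consider a group of $\lceil e^d\rceil$ points, with a unit variable $X_x\in J_x$ for each. By the above, $e^d/P$ of these variables are $c$-separated in $L^2$. By Sudakov's inequality and Gaussian concentration, with probability $1-e^{-cd}$ some $X_x$ exceeds $c_1\sqrt d$ and all $|Y_x|$ in the group are at most $3\sqrt d$. We may take $c_1\le1$.

Let $\beta=c_1/5$ and $\varrho=\sqrt{1-\beta^2}$. Write $G=\sum_{i<I}\beta\varrho^iG^i+\varrho^IG^I$ with independent copies $G^i$, and decompose $Y_x$ in the same way. Suppose that before round $i$, each surviving point has a residual $e_x=y_x-\sum_{j<i}\beta\varrho^jY_x^j$ of norm at most $\varrho^i\sqrt d$. Split the survivors into groups as above, and take $X_x=Y_x^i\cdot e_x/|e_x|$, with an arbitrary direction if $e_x=0$. Keep the best point of each successful group. With $s=|e_x|/(\varrho^i\sqrt d)\in[0,1]$, its new residual has squared norm at most
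\[
\varrho^{2i}d\,(s^2-2c_1\beta s+9\beta^2)\le\varrho^{2i+2}d .
\]
By Markov's inequality, at least half of the groups succeed with probability $1-2e^{-cd}$. In the same way, half of the final survivors have $|Y_x^I|\le3\sqrt d$, and hence $|Y_x-y_x|\le4\varrho^I\sqrt d$. Take $I=\lceil Cm\rceil$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
\emph{Step 1: polynomially small gradients.} Let $j_0$ be a large constant, $j_1=\lceil16\log_2N\rceil$ and $s_j=j2^{-j}$. Write $f=f_{j_1}$, where $f_{j+1}=f_j+s_jf^{(j)}$ for $j_0\le j<j_1$. Here the $f^{(j)}$ are independent copies of $f$, and $f_{j_0}$ is a multiple, close to one, of another copy. W.h.p.\ all these fields, suitably normalized, satisfy the bounds of $\Omega_N$. Take $\eps_1=2^{-j_0}$, and start from the separated set that the hypothesis provides for $f_{j_0}$.

Suppose we have a $\delta/2$-separated set, independent of $f^{(j)}$, on which $|\gsp f_j|\le2^{-j}$. At each of its points, let $T$ be the span of the eigenvectors of the spherical Hessian of $f_j$ with eigenvalues in $[-j^{-2},j^{-2}]$. Its dimension is at most $d=CN/j^2$. Apply Lemma \ref{lem:select} to $Y_x=\sqrt{N/\xi'(1)}\,P_T\nabla f^{(j)}(x)$, with the target that cancels $P_T\nabla f_j(x)$ and a large constant $m$. The target has norm at most $\sqrt{N/\xi'(1)}/j\le\sqrt d$. So a fraction $e^{-CN/j^2}$ of the points satisfy $|P_T\nabla f_{j+1}|\le2^{-j-2}$.

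At these points, take a Newton step in the remaining tangent directions. Its length is at most $Cj^2s_j$, and afterwards
\[
|\gsp f_{j+1}|\le2^{-j-2}+Cj^4s_j^2\le2^{-j-1}.
\]
The total displacement and the total change in $U$ are $O(\sum_{j\ge j_0}j^32^{-j})$. The total loss is a factor $e^{CN/j_0}$. So for large $j_0$, w.h.p.\ there are $e^{N(S-\eta/2)}$ points, $\delta/2$-separated, with $|\gsp f|\le N^{-16}$ and $|U-U'|\le\eta/2$.

\emph{Step 2: invertible Hessians.} Let $n'=\lceil N/\log^4N\rceil$. On $\R^{N-n'}\times\R^{n'}$, expand
\[
f(x,y)=f(x,0)+\sum_{i\le n'}y_iz_i(x)+\tfrac12y^TW(x)y+\cdots .
\]
The fields $f(\cdot,0)$, $z_1,\dots,z_{n'}$ and $W$ are independent. Each $z_i$ has covariance $\xi'/N$, and $W(x)$ is a GOE matrix with off-diagonal variance $\xi''(1)/N$. Apply Step 1 in dimension $N-n'$ to $f(\cdot,0)$. At each resulting point $(x,0)$, the spherical Hessian of $f$ is
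\[
\mathsf H=\begin{pmatrix}A&B^T\\B&W(x)-\mu\end{pmatrix},
\]
where $A$ is the spherical Hessian of $f(\cdot,0)$ and $B$ has rows $B_i=\gsp z_i(x)$. Let $T$ be the spectral subspace $\{|A|\le\log^{-5}N\}$, so that $\dim T=o(n')$. On $T$ define
\[
\Gamma_i=N^{-3}I+\sum_{j\le i}(P_TB_j)(P_TB_j)^T .
\]

For $i=1,\dots,n'$ in turn, let $w$ be a bottom unit eigenvector of $\Gamma_{i-1}$, or any unit tangent vector if $T=0$. Apply Lemma \ref{lem:select} to the normalized pair $(z_i(x),w\cdot B_i)$, with target $(0,1)$, $d=\log^2N$ and $m=O(\log N)$. The survivors have $|z_i(x)|\le N^{-20}$ and $|w\cdot B_i|\ge cN^{-1/2}$. All $n'$ applications succeed w.h.p., and the total loss is $e^{Cn'\log^3N}=e^{o(N)}$. We may assume $\|B\|\le C$ at all survivors.

If the least eigenvalue of $\Gamma_{n'}$ were at most $2N^{-3}$, every step would have multiplied $\det\Gamma_i$ by at least $cN^2$. This would give $(cN^2)^{n'}\le(CN^3)^{\dim T}$, which is false. So $|Bw|\ge N^{-3/2}|w|$ on $T$, and therefore
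\[
|Aw|+|Bw|\ge N^{-2}|w|\qquad\text{for all }w\perp x\text{ in }\R^{N-n'}.
\]

Now write $W(x)=W_0+\omega I$ with $W_0$ traceless. The scalar $\omega$ is independent of $A,B,\mu,W_0$ and has density at most $CN$. Up to an exponentially unlikely event, $\|W_0\|\le C$ and $|\omega|\le1$. If $(w_1,w_2)$ is a unit eigenvector of $\mathsf H$ with eigenvalue in $[-N^{-7},N^{-7}]$, then $N^{-2}|w_1|\le2N^{-7}+C|w_2|$, so $|w_2|\ge cN^{-2}$. Each eigenvalue of $\mathsf H$ is nondecreasing in $\omega$, and thus crosses this interval at speed at least $cN^{-4}$. A union bound over the eigenvalues shows that $\|\mathsf H^{-1}\|>N^7$ has conditional probability $O(1/N)$.

By Markov's inequality, w.h.p.\ half of the survivors have $\|\mathsf H^{-1}\|\le N^7$. They also have $|\gsp f|\le N^{-15}$. By the Newton--Kantorovich theorem, each is within $O(N^{-8})$ of a critical point of $f$. These critical points are distinct, by separation.
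\end{proof}

\section{Proof of Theorems \ref{thm:main}, \ref{thm:smooth} and Corollary \ref{cor:test}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
On $\Omega_N$ the Gibbs density is at most $e^{CN}$, with $C=C(\eps,\theta)$. So the hypothesis of Theorem \ref{thm:lower} holds for some $\delta>0$. Theorems \ref{thm:upper} and \ref{thm:lower} and the variance bound give the convergence. The function $\Phi_\eps$ is convex, as a limit of convex functions. It is semiconcave by Lemma \ref{lem:P}(2), and hence differentiable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The function $\cD$ is $C^1$. Its second derivative equals $1/(2\xi''(1))$ inside the support of $\mathrm{sc}$ and is negative outside. Thus
\begin{equation}\label{eq:D}
\cD(\mu)-\mu^2/(4\xi''(1))\quad\text{is concave.}
\end{equation}
For a fixed scheme, Lemma \ref{lem:P}(2) shows that $\inf_\theta\{\cP_0-aE-b\mu\}+\mu^2/(4\xi''(1))$ is concave in $(E,\mu)$. So $\Sigma$ is concave. As an infimum of continuous functions, it is upper semicontinuous. By concavity, $\sup_B\Sigma=\sup_{\bar B}\Sigma$ in case (1).

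\emph{Upper bound.} Write $f=(f'+\sqrt sf'')/\sqrt{1+s}$ with independent copies $f',f''$, and put $\eps=s\xi'(1)$. Given $f'$, the density of $\gsp f(x)$ at zero is
\[
\Big(\frac{N(1+s)}{2\pi\eps}\Big)^{(N-1)/2}e^{-N|\gsp f'(x)|^2/2\eps}.
\]
Let $\Omega$ be the event that $f,f',f''$ all satisfy the bounds of $\Omega_N$. On $\Omega$, the determinant of the spherical Hessian of $f$ is at most $e^{N\cD(\mu(x))+o(N)}$ in absolute value, and the vectors $U(x)$ for $f$ and $f'$ differ by at most $C\sqrt s$. For a bounded set $B'$ and any $\theta$, the Kac--Rice formula \cite[Chapter 6]{AW} gives
\[
\E[\Crt_N(B')\mathbf 1_\Omega\,|\,f']\le Z_{N,\eps}(\theta;f')\exp N\Big(\tfrac12+\sup_{B'}\big(\cD(\mu)-aE-b\mu\big)+C_\theta\sqrt s+o(1)\Big).
\]
Apply Markov's inequality and Theorem \ref{thm:smooth}. For a fixed scheme, $\cP_\eps\to\cP_0$ as $s\to0$. Hence, whenever $S>\Sigma(U_0)$, the point $U_0$ has a neighborhood $B'$ with $\Crt_N(B')\le e^{NS}$ w.h.p. Since $U(x)$ is bounded on $\Omega_N$, compactness gives the upper bound in (1), and also (2).

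\emph{Lower bound.} Fix $U_0=(E_0,\mu_0)\in B$ with $\Sigma(U_0)>0$. Note that $\xi''(1)>\xi'(1)$. Take $\eta>0$ with $2\eta<\min\{\Sigma(U_0),\frac12\log(\xi''(1)/\xi'(1))\}$. Take $\delta$ so that $C\sqrt\delta<\eta/2$ in Lemma \ref{lem:cap}, and take $M_0$ large. Define
\[
\Sigma_\eps(U)=\tfrac12+\cD(\mu)+\inf_\theta\{\Phi_\eps(\theta)-\theta\cdot U\},\qquad G_\eps(M)=\max_U\{\Sigma_\eps(U)-M|U-U_0|^2\},
\]
where $U=(E,\mu)$. The function $\Phi_\eps$ is Lipschitz, uniformly in $\eps$. So $\Sigma_\eps\le C$, it equals $-\infty$ outside a fixed bounded set, and $G_\eps$ is continuous. By Lemma \ref{lem:P}(2) and (3), for small $\eps$,
\[
G_\eps(0)\ge\Sigma_\eps(0)\ge\tfrac12\log\frac{\xi''(1)}{\xi'(1)+\eps}>\eta .
\]

Let $\eps$ be small in terms of $\eta,\delta,M_0$. Suppose $M\le M_0$ and $G_\eps(M)\ge\eta$, and let $U'=(E',\mu')$ be a maximizer. We claim:
\begin{itemize}
\item[(a)] W.h.p.\ there is a $\delta$-separated set of $e^{N(\Sigma_\eps(U')-\eta)}$ points with $|\gsp f|\le\eps^{0.49}$ and $|U-U'|\le\eps$.
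\item[(b)] $G_\eps(M)\ge\Sigma(U_0)-\eta$.
\end{itemize}

By convex duality, $U'=\nabla\Phi_\eps(\theta)$ for $\theta=2M(U_0-U')+(0,\cD'(\mu'))$, and this $\theta$ is bounded uniformly in $\eps$. Consider the Gibbs measure at $\theta$. By Theorem \ref{thm:smooth}, w.h.p.\ it gives exponentially small mass to $\{|U-U'|>\eps\}$. Since $\Phi_\eps\ge-C$, the same is true of $\{|\gsp f|>\eps^{0.49}\}$. By Lemma \ref{lem:cap}, the remaining part of any ball of radius $\delta$ has mass at most $e^{-N(\Sigma_\eps(U')-2\eta/3)}$. A maximal separated subset therefore proves (a).

The same estimate verifies the hypothesis of Theorem \ref{thm:lower} with $\delta^2/2$, a number that does not depend on $\eps$. So there is a scheme with $q_{k-1}\le1-\delta^2/2$ and $\cP_\eps(\theta,\bq)\le\Phi_\eps(\theta)+\eps$. Consider the quadratic polynomial
\[
\phi(s)=\cP_0(\theta+(0,s),\bq)-\Phi_\eps(\theta)-s\mu' .
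\]
By Lemma \ref{lem:P}(4) and the convexity of $\Phi_\eps$, we have $\phi(0)\le C\eps$, and $\phi\ge-C\eps$ on $[-1,1]$. Also $\phi''\le2\xi''(1)$. Hence $|\phi'(0)|\le C\sqrt\eps$. Use this scheme and $\theta+(0,s)$ in \eqref{eq:Sigma}, with $s=(\mu_0-\mu')/(2\xi''(1))$. We get
\begin{align*}
\Sigma(U_0)&\le\Sigma_\eps(U')+\cD(\mu_0)-\cD(\mu')-\theta\cdot(U_0-U')-\frac{(\mu_0-\mu')^2}{4\xi''(1)}+C\sqrt\eps\\
&\le\Sigma_\eps(U')-2M|U_0-U'|^2+C\sqrt\eps,
\end{align*}
where the second line uses \eqref{eq:D}. This proves (b).

By (b), on $[0,M_0]$ the continuous function $G_\eps$ takes no value in $[\eta,\Sigma(U_0)-\eta)$. Since $G_\eps(0)>\eta$, we get $G_\eps(M_0)\ge\Sigma(U_0)-\eta$. The maximizer for $M_0$ therefore satisfies $\Sigma_\eps(U')\ge\Sigma(U_0)-\eta$ and $|U'-U_0|\le C/\sqrt{M_0}$. For small $\eta$, (a) and Theorem \ref{thm:exact} give w.h.p.\ at least $e^{N(\Sigma(U_0)-3\eta)}$ critical points with $|U-U_0|\le\eta+C/\sqrt{M_0}$. As $\eta$ and $M_0$ are arbitrary, the lower bound in (1) follows.
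\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:test}]
Take $k=2$, $q_1=c$ and $m_1=1-s$. The braces in \eqref{eq:P} equal
\[
\zeta(1)-\log\xi'(1)-s\Big(c-y+\log\frac{1-c}{1-y}+\zeta(c)+2r_1\chi'(c)+r_1^2(\xi''(c)+\rho_2)\Big)+O(s^2(1+r_1^2)),
\]
where $\rho_2=(\xi'(1)-\xi'(c))/(1-c)$. Maximizing over $r_1$ gives $2\cP_0=\zeta(1)-\log\xi'(1)-s\Psi(c)+O(s^2)$. For small $s>0$, this is below the value for $k=1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ASS} M. Aizenman, R. Sims and S. L. Starr. Extended variational principle for the Sherrington--Kirkpatrick spin-glass model. \emph{Phys. Rev. B} 68 (2003).

\bibitem{AGZ} G. W. Anderson, A. Guionnet and O. Zeitouni. \emph{An Introduction to Random Matrices}. Cambridge University Press, 2010.

\bibitem{AB} A. Auffinger and G. Ben Arous. Complexity of random smooth functions on the high-dimensional sphere. \emph{Ann. Probab.} 41 (2013).

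\bibitem{ABC} A. Auffinger, G. Ben Arous and J. \v Cern\'y. Random matrices and complexity of spin glasses. \emph{Comm. Pure Appl. Math.} 66 (2013).

\bibitem{AG} A. Auffinger and J. Gold. The number of saddles of the spherical $p$-spin model. arXiv:2007.09269.

\bibitem{AW} J.-M. Aza\"is and M. Wschebor. \emph{Level Sets and Extrema of Random Processes and Fields}. Wiley, 2009.

\bibitem{BS} D. Belius and M. A. Schmidt. Complexity of local maxima of given radial derivative for mixed $p$-spin Hamiltonians. Preprint, 2022.

\bibitem{BSZ} G. Ben Arous, E. Subag and O. Zeitouni. Geometry and temperature chaos in mixed spherical spin glasses at low temperature: the perturbative regime. \emph{Comm. Pure Appl. Math.} 73 (2020).

\bibitem{Boursier} J. Boursier. The Legendre structure of the TAP complexity for the Ising spin glass. arXiv:2604.20660.

\bibitem{BM} A. J. Bray and M. A. Moore. Metastable states in spin glasses. \emph{J. Phys. C} 13 (1980).

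\bibitem{Chen13} W.-K. Chen. The Aizenman--Sims--Starr scheme and Parisi formula for mixed $p$-spin spherical models. \emph{Electron. J. Probab.} 18 (2013).

\bibitem{ChenSen} W.-K. Chen and A. Sen. Parisi formula, disorder chaos and fluctuation for the ground state energy in the spherical mixed $p$-spin models. \emph{Comm. Math. Phys.} 350 (2017).

\bibitem{HS} B. Huang and M. Sellke. A constructive proof of the spherical Parisi formula. arXiv:2311.15495.

\bibitem{JT} A. Jagannath and I. Tobasco. Low temperature asymptotics of spherical mean field spin glasses. \emph{Comm. Math. Phys.} 352 (2017).

\bibitem{KD} J. Kent-Dobias. When is the average number of saddle points typical? \emph{Europhys. Lett.} 143 (2023).

\bibitem{KDK} J. Kent-Dobias and J. Kurchan. How to count in hierarchical landscapes: a full solution to mean-field complexity. \emph{Phys. Rev. E} 107 (2023), 064111. Equation numbers refer to arXiv:2207.06161.

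\bibitem{MP} M. M\'ezard and G. Parisi. Replica field theory for random manifolds. \emph{J. Phys. I} 1 (1991).

\bibitem{Mourrat1} J.-C. Mourrat. Nonconvex interactions in mean-field spin glass models. \emph{Probab. Math. Phys.} 2 (2021).

\bibitem{Mourrat2} J.-C. Mourrat. Free energy upper bound for mean-field vector spin glasses. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 59 (2023).

\bibitem{PanUltra} D. Panchenko. The Parisi ultrametricity conjecture. \emph{Ann. of Math.} 177 (2013).

\bibitem{PanBook} D. Panchenko. \emph{The Sherrington--Kirkpatrick Model}. Springer, 2013.

\bibitem{PanPotts} D. Panchenko. Free energy in the Potts spin glass. \emph{Ann. Probab.} 46 (2018).

\bibitem{PanVector} D. Panchenko. Free energy in the mixed $p$-spin models with vector spins. \emph{Ann. Probab.} 46 (2018).

\bibitem{RBBC} V. Ros, G. Ben Arous, G. Biroli and C. Cammarota. Complex energy landscapes in spiked-tensor and simple glassy models: ruggedness, arrangements of local minima, and phase transitions. \emph{Phys. Rev. X} 9 (2019), 011003.

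\bibitem{Subag17} E. Subag. The complexity of spherical $p$-spin models---a second moment approach. \emph{Ann. Probab.} 45 (2017).

\bibitem{Subag21} E. Subag. Following the ground states of full-RSB spherical spin glasses. \emph{Comm. Pure Appl. Math.} 74 (2021).

\bibitem{Subag26} E. Subag. Geometry of spherical spin glasses. arXiv:2601.15966.

\bibitem{SZ} E. Subag and O. Zeitouni. Concentration of the complexity of spherical pure $p$-spin models at arbitrary energies. \emph{J. Math. Phys.} 62 (2021).

\bibitem{Tal} M. Talagrand. \emph{Mean Field Models for Spin Glasses, Volume II}. Springer, 2011.

\bibitem{Zhou} Y. Zhou. The spherical mixed $p$-spin glass at zero temperature. arXiv:2303.04943.

\end{thebibliography}

\end{document}
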